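\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\bL}{\boldsymbol\Lambda}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bI}{\mathbf I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
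\newcommand{\no}[1]{{:}\,#1\,{:}}

\begin{document}
\title[Q-operators of superconformal field theory]{Spectrum and asymptotics of the Q-operators of superconformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Q-operators attached to $U_q(C^{(2)}(2))$ in $N=1$ superconformal field theory are studied at all levels of both sectors, for nonresonant parameters. We show that they are entire functions and that they are spectral determinants of Schr\"odinger operators with trivial monodromy, which classify the eigenvalues. Their expansion at infinity is generated by the local integrals of motion and by the Q-operators of the dual coupling. This proves the conjecture of Kulish and Zeitlin on the transfer matrix of the three-dimensional representation.
\end{abstract}
\maketitle

\section{Introduction}

Baxter's Q-operator entered conformal field theory in the work of V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov \cite{blz2} on the quantum KdV model. It is constructed there as a power series in the spectral parameter, and representation theory supplies functional relations for it. These relations say little about the spectrum until one knows how the series behaves at infinity. The conjectures of \cite{blz2} predict an entire function whose asymptotic expansion generates the local integrals of motion and the nonlocal integrals of the dual model. Later P.~Dorey and R.~Tateo \cite{dt} recognised a vacuum eigenvalue as the spectral determinant of a Schr\"odinger operator. This was proved for all momenta in \cite{blz3}, and in \cite{blz4} the excited states were conjecturally matched with potentials having apparent singularities. These statements are known as the ODE/IM correspondence; see \cite{mr} for recent results at the free-fermion point.

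The integrable structure of $N=1$ superconformal field theory (SCFT) is governed by $U_q(C^{(2)}(2))$. Its Q-operators were introduced by P.~Kulish and A.~Zeitlin \cite{kz}, and I.~Ip and Zeitlin \cite{iz} obtained the Baxter and fusion relations from prefundamental representations. Both papers end with open problems. According to \cite{kz}, the logarithm of the transfer matrix $\bT_2$ of the three-dimensional representation should tend to zero at infinity and expand in the local integrals of motion. In \cite{iz} it is supposed that the Q-operators have analytic properties similar to those in \cite{blz2}. Differential equations for the model have been proposed, for the vacuum in \cite{luk} and for excited states in \cite{kl}. The correspondence has been tested numerically \cite{bs} and, on highest weight states, through WKB periods up to the sixth order \cite{tan}. We know of no proof of these statements, even for the vacuum. One obstacle is that the integrals defining the transfer matrix diverge for every physical value of the coupling.

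In this paper we solve these problems at all levels of the Neveu--Schwarz and Ramond sectors, assuming that $1$, the coupling $b^2$ and the momentum $P$ are linearly independent over $\mathbb Q$. We prove the ODE/IM correspondence, as an operator identity and as a bijection between eigenvalues and potentials. For $0<b^2<1/2$ we show that the Q-operators are entire of order $1/(1-2b^2)$ and find their full asymptotic expansion. We then prove that its coefficients are local and commute with both screening charges. The analogy with KdV fails in one respect: the Q-operators have only power growth outside a sector around the positive axis.

The proof places the model in a family of Gaudin models for $\widehat{\mathfrak{sl}}(2)$. The link with such models was proposed in \cite{ff} and developed in \cite{glvw,kl}, and our transfer matrices for tensor products are modelled on \cite{kl}. Adding a factor with the Verma module of weight zero reduces every operator identity to the vacuum. The vacuum eigenvalue is then determined by its invariance under the affine Weyl group. Several ideas are borrowed. Auxiliary points come from \cite{ffr}, polynomiality of Baxter operators from \cite{fh}, and B\"acklund transformations of Bethe polynomials from \cite{mv,fr}. Analyticity in the momentum was used in \cite{blz3}, and the relation between local integrals and the analytic continuation of nonlocal ones goes back to \cite{blz2}.

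The paper is organized as follows. Section \ref{sec:main} contains the definitions and the main theorems. In Section \ref{sec:back} we describe the symmetries of the Stokes multiplier. In Section \ref{sec:gaudin} we construct Baxter polynomials for tensor products, and in Section \ref{sec:spec} we apply them to SCFT. Section \ref{sec:asym} treats the asymptotic expansion and the local integrals of motion. Two calculations are deferred to the Appendix.

\section{Transfer matrices for SCFT and the Schr\"odinger equation}\label{sec:main}

\subsection{Q-operators}
Consider the free fields
\[
\phi(u)=iQ+iPu+\sum_{n\ne0}\frac{a_{-n}}{n}e^{inu},\qquad \xi(u)=\sum_r\xi_re^{-iru},
\]
with $[Q,P]=ib^2/2$, $[a_n,a_k]=\frac{b^2}2n\delta_{n+k,0}$ and $\{\xi_r,\xi_s\}=\delta_{r+s,0}$. Put $\mu=0$ in the Neveu--Schwarz sector, where $r\in\Z+\frac12$. Put $\mu=1$ in the Ramond sector, where $r\in\Z$ and $\sqrt2\,\xi_0$ acts as the parity. Let $\cF_P^N$ be the level $N$ subspace of the Fock space, and set
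\[
\g=\tfrac12-b^2,\qquad q_*=e^{-\pi i\g}=-ie^{\pi ib^2},\qquad p=P-\tfrac\mu4 .
\]
The parameters are called \emph{nonresonant} if $1,\g,p$ are linearly independent over $\mathbb Q$. The phases of ordered neutral products of the vertex operators $V_\pm=\xi\no{e^{\pm2\phi}}$ are fixed by
\[
V_{\sigma_1}(u_1)\cdots V_{\sigma_{2n}}(u_{2n})=\prod_{j<k}\Big(2\sin\frac{u_j-u_k}2\Big)^{2b^2\sigma_j\sigma_k}\xi(u_1)\cdots\xi(u_{2n})\no{e^{2\sum\sigma_j\phi(u_j)}}.
\]

\begin{Def}
The transfer matrix is the formal series
\begin{equation}\label{T}
\bT(\e)=2\cos2\pi p+\sum_{n\ge1}\Big(\frac{2i\e}{\Gamma(\g)^2}\Big)^n\sum_{\sigma=\pm}e^{-2\pi i\sigma p}\!\!\int\limits_{2\pi>u_1>\dots>u_{2n}>0}\!\!V_\sigma(u_1)V_{-\sigma}(u_2)\cdots V_{-\sigma}(u_{2n})\,du .
\end{equation}
The integrals are defined by analytic continuation from $\Re b^2\ll0$ (Lemma \ref{cont}). For nonresonant parameters, the series $\bA_\pm=1+O(\e)$ are the unique solutions of the Baxter relation
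\begin{equation}\label{TQ}
\bT(\e)\bA_\pm(\e)=e^{\pm2\pi ip}\bA_\pm(q_*^2\e)+e^{\mp2\pi ip}\bA_\pm(q_*^{-2}\e).
\end{equation}
We also put $\bT_2(\e)=(-1)^\mu\big(\bT(q_*\e)\bT(q_*^{-1}\e)-1\big)$.
\end{Def}

Thus we regularize the path-ordered exponential by analytic continuation. In the Ramond sector, with $\e$ proportional to $\lambda^2$, the operators $i\bT$, $\bT_2$ and $\lambda^{\mp2P/\g}\bA_\pm$ are the operators $\bT_1$, $\bT_2$ and $\mathbf Q_\pm$ of \cite{iz} up to normalization. A tilde will denote the \emph{dual} model, obtained by $b^2\mapsto1/4b^2$, $\phi\mapsto\phi/2b^2$. It acts in the same Fock space and has $\tilde\g=-\g/2b^2$, $\tilde P=P/2b^2$.

\subsection{The differential equation}
Let $U=p^2+O(z)$ and $g=1+O(z)$ be formal series over a finite-dimensional commutative algebra. Consider the equation
\begin{equation}\label{ODE}
\psi''=\big(U(z)+e^yg(z)\big)\psi,\qquad z=\e e^{-\g y},
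\end{equation}
where the prime is $\partial_y$. It has a WKB solution
\begin{equation}\label{WKB}
\varrho^{-1/2}\exp\Big(-\int\varrho\,dy\Big),\qquad \varrho=\sum_{j\ge0}e^{(1/2-j)y}\varrho_j(z),\qquad\varrho_0=\sqrt g .
\end{equation}
The primitive is taken termwise: $z^ne^{(1/2-j)y}$ is divided by $\frac12-j-n\g$. In powers of $\e$, \eqref{ODE} is a chain of inhomogeneous Bessel equations. Hence there is a unique solution $\chi$, a power series in $\e$, whose coefficients have the asymptotic expansions \eqref{WKB} as $\Re y\to+\infty$, $|\Im y|<3\pi$. Its constant term is $2\pi^{-1/2}K_{2p}(2e^{y/2})$. There are also Frobenius solutions $\psi_\pm=e^{\pm py}(1+\dots)$, with a series in $e^y$ and $z$ in the brackets.

The solutions $\chi_k=\chi(y-2\pi ik,q_*^{2k}\e)$ satisfy $\Wr(\chi_k,\chi_{k+1})=2i$. So we can define the \emph{Stokes multiplier} $\cT(\e)=\sum\cT_n\e^n$ and the \emph{spectral determinants} $\mathcal A_\pm(\e)$ by
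\begin{equation}\label{stokes}
\chi_1+\chi_{-1}=\cT\chi,\qquad \sqrt\pi\,\chi=\Gamma(2p)\mathcal A_+\psi_-+\Gamma(-2p)\mathcal A_-\psi_+ .
\end{equation}
They satisfy \eqref{TQ}, and $\mathcal A_\pm(0)=1$.

Now fix $N$. Put $m=1$ in the Ramond sector. In the Neveu--Schwarz sector put $m=0$ if $N\in\Z$ and $m=2$ otherwise. Write $\theta=z\partial_z$. To a polynomial $\tau$ with $\tau(0)=1$ we attach equation \eqref{ODE} with $g=(1-z)^2$ and
\begin{gather}
U=p^2+\g^2\Big[\frac{m(m+2)z}{4(1-z)^2}+\frac{Hz}{1-z}-\Big(\frac1\g+\frac{2z}{1-z}\Big)\theta\ln\tau-2\theta^2\ln\tau\Big],\label{U}\\
H=-\frac{2b^2}{\g}\lfloor N\rfloor-\mu\Big(\frac p\g+\frac14\Big).\notag
\end{gather}
We say that $\tau$ has \emph{trivial monodromy} if, for every $\e\neq0$ and near every $z\in\C^*$, each solution is $(1-z)^{m/2}$ times a meromorphic function.

\subsection{Main results}

\begin{Thm}\label{thmA}
Let the parameters be nonresonant. The coefficients of $\bT$ generate a commutative algebra $\cB\subset\operatorname{End}\cF_P^N$. There is a unique $\tau\in\cB[z]$ with $\tau(0)=1$ such that $\bT=\cT$ and $\bA_\pm=\mathcal A_\pm$ for the potential \eqref{U}. Its eigenvalues give a bijection between the distinct eigenvalues of $\bT$ on $\cF_P^N$ and the complex polynomials of degree $\lfloor N\rfloor$ with constant term $1$ and trivial monodromy.
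\end{Thm}

For this potential the $\varrho_j$ are rational functions with coefficients in $\cB$. Put
\begin{equation}\label{I}
\delta_j=\frac{2j-1}{2\g},\qquad \bI_{2j-1}=-\frac1\g\Res_{z=1}z^{\delta_j-1}\varrho_j(z)\,dz\qquad(j\ge1).
\end{equation}

\begin{Thm}\label{thmB}
Suppose in addition that $0<b^2<\frac12$. Then $\bT$ and $\bA_\pm$ are entire functions of $\e$, and every eigenvalue of $\bA_\pm$ has order $1/(1-2b^2)$. The coefficients of $\tilde\bA_\pm$ lie in $\cB$. There are invertible $\mathbf C_\pm\in\cB$ such that, as $\e\to\infty$ in a closed subsector of $|\arg(-\e)|<\pi(1-\g)$,
\begin{equation}\label{Aas}
\bA_\pm(\e)\sim\mathbf C_\pm(-\e)^{\mp P/b^2}\exp\Big(\sum_{j\ge1}\frac{\pi\,\bI_{2j-1}}{\sin\pi\delta_j}(-\e)^{-\delta_j}\Big)\tilde\bA_\pm(\tilde\e),
\end{equation}
where $\tilde\e=-(2b^2)^{\g/b^2}(-\e)^{-1/2b^2}$. In closed subsectors of $|\arg\e|<2\pi\min(\g,2b^2)$,
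\begin{equation}\label{Tas}
\ln\bT_2(\e)\sim2\pi\sum_{j\ge1}(-1)^j\,\bI_{2j-1}\,\e^{-\delta_j}.
\end{equation}
\end{Thm}

Give $\partial^k\phi$ weight $k$ and $\partial^k\xi$ weight $k+\frac12$.

\begin{Thm}\label{thmC}
Under the same assumptions, $\bI_{2j-1}=\int_0^{2\pi}\no{O_{2j}(u)}\,du\ne0$. Here $O_{2j}$ is a differential polynomial in $\partial\phi$ and $\xi$ of weight at most $2j$, independent of $P$ and $N$. Moreover
\begin{equation}\label{scr}
[\bI_{2j-1},V_\pm(u)]=\partial_u\no{O^\pm(u)e^{\pm2\phi(u)}}
\end{equation}
for some differential polynomials $O^\pm$.
\end{Thm}

Property \eqref{scr} is the one that singles out the local integrals of motion in \cite{kz}. So \eqref{Tas} and Theorem \ref{thmC} prove the conjecture made there. We do not treat resonant parameters, and we do not claim that the spectrum is simple.

\begin{Ex}
For the Neveu--Schwarz vacuum the equation is $\psi''=\big(P^2+(e^{y/2}-\e e^{b^2y})^2\big)\psi$. At level $1$ one has $\tau=1-2b^2z$, and the potential acquires the term $-2(\ln\tau)''$. Both \eqref{T} and \eqref{stokes} then give, for the coefficient of $\e$, its vacuum value times $1+8\g b^4/(\g^2-4P^2)$. At any level the terms with $\tau$ drop out of the residue defining $\bI_1$, and
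\[
\bI_1=\frac{b^2}{2\g}\Big(\frac{P^2}{b^2}+N-\frac{1-\mu}{16}\Big)=\frac{b^2}{2\g}\Big(L_0-\frac c{24}\Big).
\]
\end{Ex}

\section{B\"acklund transformations and the Stokes multiplier}\label{sec:back}

Let $\widehat{\mathfrak{sl}}(2)$ have the basis $e_n,f_n,h_n,K,d$, with $[e_n,f_k]=h_{n+k}+nK\delta_{n+k,0}$ and $[d,e_n]=ne_n$. Identify $\mathfrak h=\langle h_0,K,d\rangle$ with its dual by the invariant form with $(h_0,h_0)=2$, $(K,d)=1$. Then $\alpha_1=h_0$, $\alpha_0=K-h_0$ and $\rho=\frac12h_0+2d$. We encode the parameters in
\[
\kappa=\g^{-1}(d-ph_0)+cK\in\mathfrak h,
\]
where $c$ plays no role and is zero unless $\kappa$ has been reflected.

For $\La(z)\in z\mathfrak h[[z]]$ define $g_i=1+O(z)$ by $\theta\ln g_i=-(\La,\alpha_i)$, and consider the system
\begin{equation}\label{sys}
\Psi_1'=F_1\Psi_0,\quad\Psi_0'=F_0\Psi_1,\qquad F_1=e^{-2py}g_1,\quad F_0=e^{(1+2p)y}g_0 .
\end{equation}
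Note that $F_i$ is proportional to $z^{-(\kappa,\alpha_i)}g_i$. The function $\psi=F_1^{-1/2}\Psi_1$ satisfies \eqref{ODE} with
\[
g=g_0g_1,\qquad U=w^2+w',\qquad w=p+\tfrac\g2\theta\ln g_1 .
\]
Let $\cT[\La]$ be the Stokes multiplier of this equation, and put
\[
\cS[\La]=\tfrac12(\La,\La)+(\kappa,\La)+(\rho,\theta\La).
\]
For $c=0$ one checks directly that
\begin{equation}\label{US}
U=p^2+\g^2\big(\cS[\La]-(\kappa+\La,K)(\La,d)-2\theta(\La,d)\big).
\end{equation}

Let $Y_i=1+O(z)$ be the series for which $z^{-(\kappa,\alpha_i)}Y_i$ is proportional to a primitive of $F_i$. The \emph{B\"acklund transformation} $s_i$ reflects $\kappa$ in $\alpha_i$ and adds $\alpha_i\theta\ln Y_i$ to $\La$. We also put $\omega(p,g_0,g_1)=(-p-\frac12,g_1,g_0)$. On such triples $s_0=\omega s_1\omega$.

\begin{Lem}\label{back}
The maps $s_i$ preserve $g$, $\cS$ and $\cT$, while $\omega$ changes the sign of $\cT$. If $\sqrt g$ and the $g_i$ are rational before and after one of these maps, then $\varrho_j$ changes by a term for which $z^{\delta_j-1}\varrho_j\,dz$ has no residues in $\C^*$.
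\end{Lem}

\begin{proof}
Put $\Upsilon=\int F_i\,dy$. The map $s_i$ adds $\alpha_i\varphi$ to $\kappa+\La$, where $\varphi=\theta\ln\Upsilon$. Since $\theta\varphi+\varphi^2+(\kappa+\La,\alpha_i)\varphi=0$, it preserves $\cS$. It acts on \eqref{sys} by the gauge transformation
\begin{equation}\label{gauge}
(\Psi_i,\Psi_{1-i})\mapsto(\Psi_i/\Upsilon,\ \Upsilon\Psi_{1-i}-\Psi_i).
\end{equation}
Both facts hold for any choice of the primitive. The map $s_1$ does not change \eqref{ODE}.

The map $\omega$ acts by $\psi\mapsto-(e^yg)^{-1/2}(\psi'-w\psi)$. This multiplies \eqref{WKB} by a series $1+O(e^{-y/2})$, whose coefficients are rational in the rational case. Its logarithm has no term independent of $y$. So $\chi$ goes to the new $\chi$, and $\varrho\,dy$ changes by an exact form. Finally, $e^{-y/2}$ changes sign under $y\mapsto y\pm2\pi i$, and hence so does $\cT$.
\end{proof}

Write $g_i=\sum g_{i,n}z^n$ and give $g_{i,n}$ degree $n$. Then $\cT_n$ is a homogeneous polynomial of degree $n$, entire in $p$ and meromorphic in $\g$. A perturbation $e^{-sy}$ of the Bessel potential changes $\ln\mathcal A_+$, to first order, by the analytic continuation of
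\[
\int_{-\infty}^\infty2I_{2p}(2e^{y/2})K_{2p}(2e^{y/2})e^{-sy}dy=\frac{\Gamma(-s)\Gamma(2p-s)\Gamma(1+2s)}{\Gamma(1+s)\Gamma(1+s+2p)} .
\]
Together with \eqref{TQ}, this gives the linear part of $\cT_n$. With $s=n\g$,
\begin{equation}\label{lin}
\cT_n=\frac{4\pi^2\Gamma(2s-1)}{\Gamma(s)^2\,\Gamma(s+2p)\Gamma(s-2p)}\Big(\frac{2s-1}{s+2p}\,g_{1,n}-g_{0,n}-g_{1,n}\Big)+\dots
\end{equation}
Hence, for nonresonant parameters, $\cT$ and $g$ determine $g_1$ by a triangular polynomial recursion.

\section{Tensor products and Baxter polynomials}\label{sec:gaudin}

\subsection{Transfer matrix and Gaudin Hamiltonians}
Let $W=\bigotimes_aW_a$ be a finite tensor product of highest weight modules with highest weights $\La_a$. Attach distinct numbers $\zeta_a\in\C^*$ to the factors. We work in a weight space $W[\nu]$, where
\[
\nu=\sum_a\La_a-\beta,\qquad\beta=\beta_0\alpha_0+\beta_1\alpha_1,\qquad\mu=(\nu,h_0).
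\]
Put $e(x)=\sum e_nx^{-n}$, $f(x)=\sum f_nx^{-n}$, and
\[
J_+(x)=\sum_ae^{(a)}(x),\qquad J_-(x)=\sum_a\zeta_af^{(a)}(x),\qquad E(x)=\exp\Big(\g\sum_{n>0}\frac{h_n}nx^{-n}\Big),
\]
where $h_n$ acts on all the factors.

Let $\mathcal C_n$ be the space of unions $I$ of $n$ disjoint arcs of the unit circle. Denote the endpoints by $x_j=e^{iu_j}$. Put $\sigma_j=-$ at the beginning of an arc and $\sigma_j=+$ at its end, and let $\Pi=\prod_{j<k}|x_j-x_k|^{-\sigma_j\sigma_k}$. Define $G(\e)=2\cos2\pi p+\sum G_n\e^n$ by
\begin{equation}\label{G}
G_n=\frac{(-1)^n}{\Gamma(\g)^{2n}}\int_{\mathcal C_n}e^{2ip(|I|-\pi)}\,\Pi^{2\g}\,J_{\sigma_1}(x_1)\cdots J_{\sigma_{2n}}(x_{2n})\prod_jE(x_j)^{\sigma_j}\,du .
\end{equation}
The matrix elements of the operator in the integrand are rational functions, with poles of order at most two on the diagonals. By rotation invariance $G_n$ preserves $W[\nu]$.

\begin{Lem}\label{cont}
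For $\Re\g$ large the integrand vanishes at collisions of points. The operator $G_n$ is entire in $p$, and meromorphic in $\g$ with poles only at rational points. It is polynomial in the $\zeta_a$ and, for Verma modules, in the $\La_a$.
\end{Lem}

\begin{proof}
By Ptolemy's theorem each pair of arcs contributes a factor at most $1$ to $\Pi$. Hence $\Pi$ is at most the product of the chords of the arcs of $I$, and the same holds for the complement of $I$. This gives the first claim.

Compactify $\mathcal C_n$ to a manifold with corners whose facets correspond to collisions of $k$ consecutive points, $2\le k\le2n$ \cite{bt}. The integrand is a smooth density times powers of the defining functions of the facets. The exponent at such a facet lies in $2\g\lfloor k/2\rfloor+\Z$. Taylor expansion at the facets gives the continuation.
\end{proof}

The following $R$ satisfies $R+R^{21}=\Omega$, where $\Omega$ is the Casimir tensor. We put
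\begin{gather}
R=\sum_{n\in\Z}e_n\otimes f_{-n}+\frac12\sum_{n>0}h_n\otimes h_{-n}+\frac14h_0\otimes h_0+d\otimes K,\notag\\
H_a=\Big(\kappa-\frac\mu4h_0-(\nu,d)K\Big)^{(a)}+\sum_{b\ne a}r^{ab},\qquad r^{ab}=\frac{\zeta_aR^{ba}+\zeta_bR^{ab}}{\zeta_a-\zeta_b}.\label{H}
\end{gather}

\begin{Prop}\label{comm}
The operators $H_a$ on $W[\nu]$ commute with each other and with all $G_n$.
\end{Prop}

The proof is in Appendix \ref{app:comm}. Let $\ell_a=\zeta_az/(1-\zeta_az)$, and put
\[
\La(z)=\sum_a\La_a\ell_a,\qquad S(z)=\sum_{n\ge1}S_nz^n=\sum_a\Big(\tfrac12(\La_a,\La_a+2\rho)\,\theta\ell_a+H_a\ell_a\Big).
\]
The poles at $\zeta_a=\zeta_b$ cancel, so the $S_n$ are polynomial in the $\zeta_a$.

Suppose that $W[\nu]$ is spanned by a product of vectors of weights $\La'_a$. Then only the Cartan part of $R$ contributes, and
\begin{equation}\label{Hdiag}
H_a=(\kappa,\La'_a)-\tfrac12(\La'_a,\La'_a)+\sum_{b\ne a}\frac{\zeta_b\,(\La'_a,\La'_b)}{\zeta_a-\zeta_b}.
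\end{equation}
We have $\theta\ell_a=\ell_a+\ell_a^2$ and $(\zeta_a-\zeta_b)\ell_a\ell_b=\zeta_b\ell_a-\zeta_a\ell_b$. It follows that $S=\cS[\La]$ on the highest vector.

Consider next the eigenvalue of $G_n$ on the highest vector. The Cartan elements in the Lie algebra generated by the modes of $J_\pm$ are combinations of $\sum\zeta_a^jh_0^{(a)}$ and $\sum\zeta_a^jK^{(a)}$ with $j\ge1$. By the PBW theorem, this eigenvalue is therefore a homogeneous polynomial $\cG_n[\La]$ of degree $n$ in the coefficients of $g_i=\prod_a(1-\zeta_az)^{(\La_a,\alpha_i)}$. The polynomial is the same for all $W$.

For $k=0,1,2$ consider the automorphism of the derived algebra given by
\[
\omega_k:\quad e(x)\mapsto x^kf(x),\quad f(x)\mapsto x^{-k}e(x),\quad h_n\mapsto-h_n+kK\delta_{n,0}.
\]
Follow it by the conjugation that rescales $e^{(a)}$ by $\zeta_a^{-1}$ and $f^{(a)}$ by $\zeta_a$. In \eqref{G} this exchanges $I$ with its complement and produces the factor $e^{ik|I|}$. Thus
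\begin{equation}\label{sym}
G_n(p)\mapsto(-1)^kG_n(-p-k/2).
\end{equation}
Here $\omega_1$ is the diagram automorphism. Up to the signs of $e$ and $f$, the maps $\omega_0$ and $\omega_2$ are realized in integrable modules by the standard lifts of the reflections $s_1$ and $s_0$.

\subsection{Reduction to the highest vector}
From now on $\kappa$ is nonresonant. Add to $W$ the Verma module $M(0)$ at the point $\zeta=t$, and let $H_t$ be the corresponding Hamiltonian. Put $X=(W\otimes M(0))[\nu]$. Let $X'\subset X$ be the sum of the images of $(W\otimes M(-\alpha_i))[\nu]$, $i=0,1$. Then $X/X'=W[\nu]$, and $H_tX\subset X'$. The operators $G_n$, $S_n$ on $X$ preserve $X'$ and induce those of $W$ on the quotient.

\begin{Lem}\label{lift}
Let the $W_a$ be Verma modules with generic weights, and let $\beta\ne0$. For generic $t$, each $v\in W[\nu]$ has a unique lift $\iota_tv\in\ker H_t$. It is rational in $t$, and it is a Laurent polynomial only if $v=0$.
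\end{Lem}

\begin{proof}
Order the weights $-\eta$ of $M(0)$ lexicographically by the values of $h_0$ and $d$. At $t=\infty$ the off-diagonal terms of $H_t$ strictly lower this weight, and at $t=0$ they strictly raise it. The diagonal terms are, respectively,
\[
-(\kappa,\eta)-\tfrac12(\eta,\eta)\qquad\text{and}\qquad(\nu-\kappa,\eta)+\tfrac12(\eta,\eta).
\]
For $\eta\ne0$ the first is nonzero by nonresonance, and the second by genericity. So $H_t|_{X'}$ is invertible near $t=0$ and $t=\infty$, and $\iota_t$ exists and is regular at both points. Moreover, $\iota_\infty v-v\otimes1$ has only components of weight below zero, and $\iota_0v-v\otimes1$ has only components of weight above zero.

If $\iota_tv$ is a Laurent polynomial, it is constant, and hence equal to $v\otimes1$. Taking residues of $H_t$ at $t=\zeta_a$ gives $\Omega^{at}(v\otimes1)=0$ for all $a$. So $v$ is singular with respect to each factor. The factors are irreducible and $\beta\neq0$, so $v=0$.
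\end{proof}

For series $\tau_0,\tau_1$ with constant term $1$ we write
\[
\bL=\La(z)+\alpha_0\,\theta\ln\tau_0+\alpha_1\,\theta\ln\tau_1 .
\]
A factor $1-tz$ in $\tau_i$ has the same effect on $\bL$ as a tensor factor of weight $-\alpha_i$ at the point $t$.

\begin{Prop}\label{red}
Let $\Phi$ be a noncommutative polynomial in the $G_n$ and $S_n$, whose coefficients are polynomials in the Taylor coefficients of $\La(z)$. Suppose that $\Phi$ vanishes under the substitution $G_n=\cG_n[\bL]$, $S=\cS[\bL]$, for all $\La(z)$ and all polynomials $\tau_i$ of degree at most $\beta_i$. Then $\Phi=0$ on $W[\sum\La_a-\beta]$ for every $W$.
\end{Prop}

\begin{proof}
We use induction on $\beta_0+\beta_1$. The case $\beta=0$ was computed above. By polynomiality in the weights and passage to quotients, we may assume that the $W_a$ are generic Verma modules.

Let $\Phi(t)$ be the operator $\Phi$ on $X$. It is polynomial in $t$. On $W\otimes M(-\alpha_i)$ it is an expression that satisfies the hypothesis for $\beta-\alpha_i$, with the remaining factor $1-tz$ of $\tau_i$ absorbed into $\La(z)$. By induction $\Phi(t)X'=0$. Since $\Phi(t)$ commutes with $H_t$,
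\[
\iota_t\Phi v=\Phi(t)\,\iota_tv=\Phi(t)(v\otimes1).
\]
The right side is polynomial in $t$, so $\Phi v=0$ by Lemma \ref{lift}.
\end{proof}

\subsection{The vacuum eigenvalue}

\begin{Thm}\label{vac}
$\cG_n=\cT_n$ for all $n$.
\end{Thm}

\begin{proof}
\emph{Symmetry.} By \eqref{sym} with $k=1$, the map $\omega$ changes the sign of $\cG_n$. We claim that $s_1$ preserves $\cG_n$.

Take the $W_a$ integrable of level one. Consider the one-dimensional space $W[s_1\sum\La_a]$, with the parameter $s_1\kappa$ in place of $\kappa$. By \eqref{sym}, $G_n$ acts on it by $\cG_n[\La]$ at the parameter $\kappa$. By \eqref{Hdiag}, $S$ acts on it by $\cS[\La]$ at the parameter $\kappa$.

On this space $\beta_0=0$, so $\tau_0=1$. The equation $S=\cS[\bL]$ at $s_1\kappa$ then determines $\tau_1$ by a triangular recursion, with leading coefficients $n(n+(s_1\kappa,\alpha_1))\neq0$. Proposition \ref{red} gives $G_n=\cG_n[\bL]$ at $s_1\kappa$ for this $\tau_1$, and Lemma \ref{back} shows that $\tau_1=Y_1$. This is the claimed invariance. It holds for all coprime squarefree polynomials $g_0,g_1$, and hence identically.

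\emph{Uniqueness.} Both sides are meromorphic in $\g$, so we may take $\g$ real, irrational and large. By \eqref{lin}, the $\cT_k$ and the coefficients $g_{(k)}$ of $g$ are free generators of our polynomial ring over the field of meromorphic functions of $p$. Write
\[
\cG_n=\sum c_{\mathbf i,\mathbf j}(p)\,\cT_{i_1}\cdots\cT_{i_l}\,g_{(j_1)}\cdots g_{(j_r)} .
\]
The coefficient of $g_{1,k}$ in $\cT_k$ at fixed $g$ has no zeros in the strip $|\Re p|\le\frac12$. So the $c_{\mathbf i,\mathbf j}$ are holomorphic there. The symmetries give $c_{\mathbf i,\mathbf j}(p+\frac12)=(-1)^{l-1}c_{\mathbf i,\mathbf j}(p)$, so these functions are entire.

Let $\mathcal E=e^{2\pi|\Im p|}$, and let $p\to\infty$ in the strip. Use $|p|^{-2k\g}g_{i,k}$ as variables. By Lemma \ref{est}, the polynomials $\cT_k/\mathcal E$ and $\cG_n/\mathcal E$ then have coefficients $O(|p|^C)$. By Stirling's formula, the leading coefficients of the triangular system are bounded below. Solving the system, we get
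\[
c_{\mathbf i,\mathbf j}=O\big(\mathcal E^{1-l}|p|^{C'-2\g(j_1+\dots+j_r)}\big),
\]
where $C'$ does not depend on $\g$.

For $l\ge2$, and for $l=1$, $r>0$, the coefficient is (anti)periodic and decays, so it vanishes. For $l=0$ it is a series in odd powers of $e^{2\pi ip}$ of size $o(\mathcal E)$, so it vanishes too. The remaining coefficient is periodic of polynomial growth. Thus $\cG_n=c_n\cT_n$ with $c_n$ independent of $p$.

Finally take $g_0=1-z$, $g_1=1$. The last statement of Lemma \ref{est} gives $c_n=c_1^n$. Also
\[
\cG_1=\frac{2\pi}{\Gamma(\g)^2}\int_0^{2\pi}e^{2ip(u-\pi)}\Big(2\sin\frac u2\Big)^{2\g-2}du=\frac{4\pi^2\Gamma(2\g-1)}{\Gamma(\g)^2\Gamma(\g+2p)\Gamma(\g-2p)} ,
\]
which equals $\cT_1$ by \eqref{lin}. So $c_n=1$.
\end{proof}

\subsection{Baxter polynomials}
Let $\dagger$ be the anti-involution $e_n\leftrightarrow f_{-n}$, $h_n\mapsto h_{-n}$ that fixes $K$ and $d$.

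\begin{Thm}\label{baxter}
The operators $G_n$, $S_n$ generate a commutative algebra on $W[\nu]$. There are unique series $\tau_i=1+O(z)$ over this algebra with $G=\cT[\bL]$ and $S=\cS[\bL]$. They have the following properties.
\begin{enumerate}
\item[(a)] $\tau_i$ is a polynomial of degree at most $\beta_i$.
\item[(b)] Its matrix entries are rational in $p$ and $\g$.
\item[(c)] Suppose that $\nu-\kappa$ is also nonresonant. Let $\tilde\tau_i$ be the image under $\dagger$ of the polynomial $\tau_i$ built from $\zeta_a^{-1}$ and $\nu-\kappa$. Then $z^{\beta_i}\tau_i(1/z)=\tau_{i,\beta_i}\tilde\tau_i(z)$, where $\tau_{i,\beta_i}$ is the coefficient of $z^{\beta_i}$. In particular this coefficient is invertible.
\end{enumerate}
\end{Thm}

\begin{proof}
Commutativity follows from Proposition \ref{red}. The series $g$ does not depend on the $\tau_i$, so by \eqref{lin} the equation $G=\cT[\bL]$ determines $\tau_0/\tau_1$. Multiplying both $\tau_i$ by $e^\varphi$ adds $(\kappa+\La,K)\theta\varphi+2\theta^2\varphi$ to $\cS$. Since $\g^{-1}+2n\ne0$, the second equation determines $\tau_0$.

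The coefficients of $\tau_i$ are thus polynomials in $G_n$, $S_n$ and the coefficients of $\La(z)$. By Theorem \ref{vac}, those of degree above $\beta_i$ satisfy the hypothesis of Proposition \ref{red}. This proves (a).

For (b) we use the same induction. For generic Verma modules we have $\iota_t\tau_i=\tau_i(t)\iota_t$, where $\tau_i(t)$ acts on $X$ and is polynomial in $t$. The polar parts in $t$ of the right side involve only $\tau_i(t)|_{X'}$, which is rational in $p,\g$ by induction. The map taking $v$ to the polar parts of $\iota_tv$ is injective by Lemma \ref{lift}, and it is defined over $\C(p,\g)$. So $\tau_i$ is rational. Polynomiality in the weights gives the general case.

For (c), note that the images of $G_n$, $S_n$ under $\dagger$ act on all our tensor products, compatibly with submodules and quotients. On generic Verma modules they are the adjoints for the Shapovalov form. Since $R^\dagger=R^{21}+d\otimes K-K\otimes d$, formula \eqref{H} gives
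\[
H_a(\zeta,\kappa)^\dagger=-H_a(\zeta^{-1},\nu-\kappa).
\]
Hence $\tilde\tau_i$ commutes with the $H_a(\zeta,\kappa)$. It is meromorphic in the weights, and regular where $\nu-\kappa$ is nonresonant.

Now repeat the proof of Proposition \ref{red} for the difference of the two sides of (c). It vanishes for $\beta=0$, and on $X$ it is a Laurent polynomial in $t$. On $W\otimes M(-\alpha_i)$, the polynomials $\tau_i$ and $\tilde\tau_i$ of $X$ are those of this submodule multiplied by $1-tz$ and $1-z/t$. These factors are compatible with (c), so the difference kills $X'$, and Lemma \ref{lift} applies.
\end{proof}

\section{Spectrum of the transfer matrix for SCFT}\label{sec:spec}

We now prove Theorem \ref{thmA}. Integrable modules of level two have the free field realization \cite{fz}
\[
e(x)=\sqrt2\,\xi(u)\,e^{\alpha_1}x^{(h_0+1)/2}\exp\Big(\sum_{n>0}\frac{h_{-n}}{2n}x^n\Big)\exp\Big(-\sum_{n>0}\frac{h_n}{2n}x^{-n}\Big),\qquad x=e^{iu}.
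\]
The current $f(x)$ is obtained by changing the signs of $\alpha_1$ and of all $h_n$.

Let $L$ be the irreducible module with highest weight $\La_1=\frac m2h_0+2d$, placed at $\zeta_1=1$. Let $\beta_0=\lfloor N\rfloor$ and $\beta_1=\lceil N\rceil$. Putting $a_{-n}=h_{-n}/4$ and $a_n=b^2h_n/2$ for $n>0$, we identify $L[\nu]$ with $\cF^N_P$, and $(\nu,h_0)$ is the number $\mu$ of Section \ref{sec:main}. Normal ordering in \eqref{G} produces the factor
\[
2^n\prod_{j<k}\Big(2i\sin\frac{u_j-u_k}2\Big)^{\sigma_j\sigma_k}\prod_jx_j^{\sigma_j\mu/2},
\]
and \eqref{G} becomes \eqref{T}. Thus $G=\bT$.

The only Hamiltonian is the scalar $(\kappa,\nu)-\frac12(\nu,\nu)=H$. Theorem \ref{baxter} and \eqref{US} now give the potential \eqref{U} with $\tau=\tau_0$. Hence $\bT=\cT$, and $\bA_\pm=\mathcal A_\pm$ by \eqref{TQ}. The polynomial $\tau$ is unique because $\cT$ determines $U$, and $U$ determines $\tau$.

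The parameter $\nu-\kappa$ is that of the dual model. Applying $\dagger$ and $u\mapsto-u$ to \eqref{G} at this parameter replaces $E(x)$ by $\exp(-\tilde\g\sum_{n>0}h_{-n}x^n/n)$, standing on the left. The result is \eqref{T} with $\phi/2b^2$ in place of $\phi$. So $\tilde\tau_0$ is the polynomial of the dual model. By Theorem \ref{baxter}(c), $\deg\tau=\lfloor N\rfloor$ for every eigenvalue, and the coefficients of $\tilde\bT$ and $\tilde\bA_\pm$ lie in $\cB$.

\subsection{Trivial monodromy}

\begin{Lem}\label{local}
Let $\tau_0,\tau_1\in\C(z)$ satisfy $\cS[\bL]=S$, and suppose that all their iterated B\"acklund transforms are rational. Let $z_0\in\C^*$. Then a finite sequence of transformations, each lowering the order of one $\tau_i$ at $z_0$, leads to a pair with no zeros or poles at $z_0$.
\end{Lem}

\begin{proof}
Let $\eta=\eta_0\alpha_0+\eta_1\alpha_1$, where $\eta_i$ is the order of $\tau_i$ at $z_0$. Put $\La'=\La_1$ if $z_0=1$, and $\La'=0$ otherwise. Comparing double poles in $\cS[\bL]=S$ gives
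\begin{equation}\label{cas}
|\La'+\rho-\eta|^2=|\La'+\rho|^2 .
\end{equation}
The order of $F_i$ at $z_0$ is $k_i=(\La'-\eta,\alpha_i)$. If $k_i<0$, then $k_i\le-2$, since the primitive has no logarithm. In this case $s_i$ lowers $\eta_i$ and reflects $\La'+\rho-\eta$. This weight has positive level, so after finitely many steps $k_0,k_1\ge0$.

Then $\eta_0=\eta_1$, or else $z_0=1$, $m\ne1$ and $|\eta_0-\eta_1|=1$. In the first case \eqref{cas} gives $\eta=0$. In the second it reads $1=4\min(\eta_0,\eta_1)+3$, which is impossible.
\end{proof}

By \eqref{sym}, the lift of $s_i$ intertwines $G$ on $L[\nu]$ at $\kappa$ with $G$ on $L[s_i\nu]$ at $s_i\kappa$. The scalar $S$ is the same on both spaces. By Lemma \ref{back} and uniqueness, the Baxter polynomials of $L[s_i\nu]$ are the B\"acklund transforms of those of $L[\nu]$. So all iterated transforms are polynomials.

Apply Lemma \ref{local} to each character of $\cB$. Over the corresponding local factor of $\cB$ we reach a pair that is invertible at $z_0$. Its system \eqref{sys} is holomorphic there, and so is its potential if $z_0\ne1$. By \eqref{gauge}, the original system has meromorphic solutions. Thus $\tau$ has trivial monodromy. By Lemma \ref{back} we also obtain
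\begin{equation}\label{nores}
\Res_{z=z_0}z^{\delta_j-1}\varrho_j\,dz=0\qquad(z_0\ne0,1,\infty).
\end{equation}

\subsection{Completeness}
Let $\tau_0$ be a complex polynomial of degree $\lfloor N\rfloor$ with $\tau_0(0)=1$ and trivial monodromy. We must show that it is an eigenvalue of $\tau$.

In the variable $z$, the equation depends on $\e$ only through the coefficient $\e^{1/\g}$ of its last term. The monodromy stays trivial when this coefficient is zero. So $\psi''=U\psi$ has a solution $z^{-p/\g}(1-z)^{-m/2}\tau_1/\tau_0$, with $\tau_1$ rational and $\tau_1(0)=1$. By \eqref{US} the pair satisfies $\cS[\bL]=S$.

The solutions of \eqref{sys} are meromorphic. Expanding them in $\e^{1/\g}$, we see that the primitives of $F_0$ and $F_1$ are meromorphic, so $Y_0$ and $Y_1$ are rational. By \eqref{gauge} this persists under iteration. Lemma \ref{local} now shows that $\tau_1$ is a polynomial. Since $w(\infty)^2=U(\infty)=(p+\g\mu/2)^2$, nonresonance gives $\deg\tau_1=\beta_1$.

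Add $k=\beta_0+\beta_1$ Verma modules $M(\La_a)$, with $(\La_a,d)=0$, at fixed points $\zeta_a\ne1$ such that $\tau_0\tau_1(1/\zeta_a)\ne0$. Their weights range over $\C^{2k}$. Call a pair of polynomials of degrees $\beta_0,\beta_1$ \emph{simple} if their product has simple zeros, different from $1$ and from the $1/\zeta_a$. For a simple pair, $\cS[\bL]$ is regular at these zeros if and only if
\begin{equation}\label{bae}
F_i\,dy\ \text{ has no residues at the zeros of }\tau_i\qquad(i=0,1).
\end{equation}
These are $k$ linear equations on the weights, and they are independent by the Cauchy determinant. So the simple pairs, together with the weights solving \eqref{bae}, form an irreducible variety $Z$ of dimension $2k$.

Let $\Sigma$ be the variety of weights together with joint eigenvalues of the Baxter polynomials on the enlarged tensor product, for the same $\beta$. It is closed, and finite over $\C^{2k}$ of pure dimension $2k$.

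\emph{Step 1: $Z\subset\Sigma$.} At zero weights, the submodules $L\otimes\bigotimes_aM(-\alpha_{i_a})$ give a point of $\Sigma$ with $\tau_0\tau_1=\prod_a(1-\zeta_az)$. Take a nearby point of $\Sigma$ with generic weights. Its zeros are still simple and different from $1$. A zero of $\tau_i$ at $1/\zeta_a$ would force $(\La_a,\alpha_i)=0$, by \eqref{cas} with $\La'=\La_a$. So the point lies in $Z$. Thus $Z\cap\Sigma$ has dimension $2k$, and $Z\subset\Sigma$.

\emph{Step 2: our pair, with zero weights, lies in the closure of $Z$.} Near each zero $z_0$ of $\tau_0\tau_1$, Lemma \ref{local} obtains our pair from a pair without zeros by steps $\tau_i\mapsto\tau_i\int F_i\,dy$. Change the integration constants by small amounts $s$. This gives local pairs $\tau^s$ with the same $\cS$, holomorphic in $s$ on a small circle around $z_0$.

If a local pair is simple, then \eqref{bae} holds, so the next pair is holomorphic. It is simple again when the new constant avoids finitely many values. By induction $\tau^s$ is simple for generic $s$, and by continuity it is holomorphic inside the circle for all small $s$.

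Let $\hat\tau_i^s$ be the polynomial with constant term $1$ whose zeros are those of $\tau_i^s$ near all the points $z_0$. The ratios $\tau_i^s/\hat\tau_i^s$ are local units, equal to $1$ at $s=0$. Equation \eqref{bae} for $\hat\tau^s$ holds if $\sum_a(\La_a,\alpha_i)\ell_a$, summed over the new factors, is congruent modulo $\hat\tau^s_i$ to a fixed linear combination of the logarithmic derivatives of these units. The functions $\ell_a$ span $\C[z]/(\hat\tau_i^s)$, also at $s=0$. So this condition has a solution $\La_a(s)$ that tends to $0$ as $s\to0$. This proves Step 2.

Our pair is therefore an eigenvalue on $L\otimes M(0)^{\otimes k}$. On the kernel of the projection to $L$, every eigenvalue of $\tau_0\tau_1$ vanishes at some $1/\zeta_a$. Hence our pair is an eigenvalue on $L[\nu]$. This completes the proof of Theorem \ref{thmA}. \qed

\section{Asymptotic expansion and local integrals of motion}\label{sec:asym}

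\subsection{Proof of Theorem \ref{thmB}}
We use the Liouville--Green approximation \cite{olver}. It applies over $\cB$ because the leading term $e^y(1-z)^2$ is scalar. Since $\g>0$, the series $\chi$ is the Taylor series of an actual solution. This solution is holomorphic for $\Re y$ large, locally uniformly in $\e\in\C$.

Put $\tilde y=2b^2y+2\ln(-\e/2b^2)$ and $\tilde z=1/z=\tilde\e e^{-\tilde\g\tilde y}$. By Theorem \ref{baxter}(c), $g_1(z)$ is a constant multiple of $z^\mu\tilde g_1(1/z)$, so $w=2b^2\tilde w$. Thus in the new variables \eqref{ODE} is the equation of the dual model.

\emph{Convergence.} Since $\tilde\g<0$, the denominators in the Frobenius recursion for $\tilde\psi_\pm$ grow quadratically. So these series converge for all $\tilde y$ and small $\tilde z$. Regard
\[
\Phi_\pm=e^{\mp py}(-\e)^{\mp P/b^2}\tilde\psi_\pm
\]
as a function of $e^y$ and $z$. For large $z$ it is $(-z)^{\mp\mu/2}$ times a single-valued function. Continue it by means of the equation. As the monodromy is trivial, it is entire in $e^y$ and single-valued for $0<|z|\le r$, where $r$ is small. By Gronwall's inequality it is bounded by $C\exp(C|e^y|^{1/2})$ on $|z|=r$.

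Its Taylor coefficients in $e^y$ satisfy $\big((k\pm p-\g\theta)^2-U\big)\Phi_k=g\Phi_{k-1}$. The exponents at $z=0$ are $k/\g$ and $(k\pm2p)/\g$. None is an integer, except for the exponent $0$ at $k=0$. So all $\Phi_k$ are holomorphic at $z=0$, and
\begin{equation}\label{psi}
\psi_\pm=c_\pm(-\e)^{\mp P/b^2}\tilde\psi_\pm,\qquad c_\pm\in\cB^\times .
\end{equation}
Comparing Wronskians gives $c_+c_-=p/(2b^2\tilde p)$. By the maximum principle, $\psi_\pm$ converges for $|z|\le r$.

Now $\bA_\pm$ is a constant multiple of $\Wr(\chi,\psi_\pm)$, which may be evaluated at any large real $y$. So it is entire. Choosing $y$ with $|z|=r$, we get $\|\bA_\pm\|\le C\exp(C|\e|^{1/2\g})$. Relation \eqref{TQ} implies, for $s=0,1,2$,
\begin{equation}\label{wr}
2i\sin(2\pi p)\,T_s=\sum_{\pm}\pm e^{\pm2\pi i(s+1)p}\bA_+(q_*^{\pm(s+1)}\e)\bA_-(q_*^{\mp(s+1)}\e),
\end{equation}
where $T_0=1$, $T_1=\bT$ and $T_2=(-1)^\mu\bT_2$. Hence $\bT$ is entire too.

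\emph{Asymptotics.} Let $|\arg(-\e)|<\pi(1-\g)=\pi b^2+\pi/2$. There is a horizontal line on which $|\Im y|<\pi$ and $|\Im\tilde y|<\pi$, and which misses the poles of $U$. Finitely many such choices cover a closed subsector. Along the line, both terms of
\[
e^{y/2}(1-z)=e^{y/2}+2b^2e^{\tilde y/2}
\]
lie in a fixed closed subsector of the right half-plane. So \eqref{WKB} approximates $\chi$ and $\chi'$ with relative error $O(|e^{\tilde y}|^{-M})$ for any $M$, as long as $\Re\tilde y$ is large.

Stop at the point $\tilde y_1$ where $|e^{\tilde y_1}|=|\e|^c$, with $c>0$ small. There $\tilde z$ and $\tilde ze^{\tilde y/2}$ are bounded by negative powers of $|\e|$. So we may re-expand \eqref{WKB} at $z=\infty$. The termwise primitives at $z=0$ and at $z=\infty$ agree for $j=0$. For $j\geq1$ they differ by the finite part of
\[
\int e^{(1/2-j)y}\varrho_j\,dy=\frac{(-\e)^{-\delta_j}}\g\int_0^\infty x^{\delta_j-1}\varrho_j(-x)\,dx=\frac{\pi\,\bI_{2j-1}}{\sin\pi\delta_j}(-\e)^{-\delta_j}.
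\]
Here we closed the contour and used \eqref{nores}. Let $\mathcal I$ be the formal sum of these terms. At $\tilde y_1$, the solution $\chi$ and its derivative agree with $(2b^2)^{-1/2}e^{\mathcal I}\tilde\chi$ to all orders in $1/|\e|$.

On the segment from $\tilde y_1$ back to $\Re\tilde y=0$, truncations of the series $\tilde\chi$ satisfy the equation with relative error as small as any given power of $1/|\e|$. In this direction $\chi$ is the growing solution, so by variation of constants the errors are not amplified. Thus $\chi\sim(2b^2)^{-1/2}e^{\mathcal I}\tilde\chi$ for bounded $\tilde y$ on the line. Together with \eqref{stokes} and \eqref{psi}, this gives \eqref{Aas}, with
\[
\mathbf C_\pm=\frac{\Gamma(\pm2\tilde p)}{\sqrt{2b^2}\,\Gamma(\pm2p)\,c_\mp},\qquad\mathbf C_+\mathbf C_-=\frac{\sin2\pi p}{\sin2\pi\tilde p}.
\]

Suppose that an eigenvalue of $\bA_\pm$ had order less than $1/2\g$. By \eqref{Aas} and the Phragm\'en--Lindel\"of theorem it would be a polynomial. This contradicts \eqref{Aas}, because $P/b^2\notin\Z$.

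Finally, substitute \eqref{Aas} into \eqref{wr} with $s=2$. We have $-q_*^{\pm3}\e=e^{\pm i\vartheta}\e$, where $\vartheta=\pi(1-3\g)$. Both arguments lie in the sector of \eqref{Aas} when $|\arg\e|<2\pi\min(\g,2b^2)$. Since $\vartheta/2b^2=\pi(1+\tilde\g)$, the dual arguments are $\tilde q_*^{\pm1}$ times a common value. The phases are
\[
e^{\pm(6\pi ip-2i\vartheta P/b^2)}=(-1)^\mu e^{\pm2\pi i\tilde p}.
\]
So the dual series combine to $(-1)^\mu2i\sin2\pi\tilde p$, by the dual of \eqref{wr} with $s=0$. The remaining exponentials give \eqref{Tas}, because $\cos\delta_j\vartheta=(-1)^j\sin\pi\delta_j$. \qed

\subsection{Proof of Theorem \ref{thmC}}
Fix $j$ and a finite set of levels. By Theorem \ref{baxter}(b), $\bI_{2j-1}$ is given for generic parameters by a rational function of $P$ and $\g$. By \eqref{nores}, the residue in \eqref{I} is continuous in the parameters even when poles collide. So the same rational function gives $\bI_{2j-1}$ at all nonresonant points.

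\emph{Locality.} Let $n>2j$ be a prime, and put $\g_n=(1-2j)/2n$. For all but finitely many $n$, and generic $P$, the polynomial $\tau$ is regular at $\g=\g_n$ and has invertible leading coefficient. We compute the residue at $\g_n$ of the coefficient of $\e^n$ in $\bT=\cT$ in two ways.

At $\g_n$ we have $\delta_j=-n$, and $\varrho_j=O(z^{1-2j})$ at infinity. By the residue theorem and \eqref{nores}, the coefficient of $z^n$ in $\varrho_j$ is $\g_n\bI_{2j-1}$. Modulo $\e^{n+1}$, this is the only term of \eqref{WKB} whose primitive has a pole at $\g_n$. It contributes to $\chi$ the factor
\[
\exp\Big(\frac{\g_n\bI_{2j-1}\,\e^n}{n(\g-\g_n)}\Big).
\]
Since $q_*^{2n}=-1$ at $\g_n$, formula \eqref{stokes} shows that the residue of $\cT_n$ is $-\frac{4\g_n}n\cos(2\pi p)\,\bI_{2j-1}$.

On the other hand, consider the facets in the proof of Lemma \ref{cont}. At $\g_n$ the exponent is an integer only where all $2n$ points collide. Near such a facet put $u_k=u+tv_k$, with $1=v_1>\dots>v_{2n}=0$. By Wick's theorem and Taylor's formula, the integrand of \eqref{T} has the expansion
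\[
e^{\mp2\pi ip}\sum_{l\ge0}t^{2n\g-2+l}\,\no{O_l^\pm(u;v)}\,dt\,du\,dv .
\]
Here $O^\pm_l$ is a differential polynomial of weight at most $l$, whose coefficients do not depend on $P$. The pole comes from $l=2j$, and the regularized integral over $v$ has no pole at $\g_n$. So the residue is $e^{-2\pi ip}X_++e^{2\pi ip}X_-$, where $X_\pm$ are integrals of local densities of weight at most $2j$. The functions $e^{\pm2\pi ip}$ are independent over the rational functions of $p$. Hence $\bI_{2j-1}$ is proportional to $X_+$ at $\g=\g_n$.

The local functionals of weight at most $2j$ form a finite-dimensional space. Their normal ordered quantizations have matrix entries polynomial in $P$ and $b^2$. For $b\neq0$, a basis of this space remains independent on sufficiently many levels, uniformly in $b$. The rational function $\bI_{2j-1}$ lies in the span of this basis for infinitely many values of $\g$, and hence identically. The coefficients are unique, so they do not change when more levels are added. This gives $O_{2j}$. The vacuum eigenvalue has the leading term $\g^{-1}\binom{1/2}{j}\binom{\delta_j-1}{2j-2}P^{2j}$, so $\bI_{2j-1}\ne0$.

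\emph{Screening charges.} Write $[\bI_{2j-1},V_\pm]=\no{B_\pm e^{\pm2\phi}}$, where $B_\pm$ are odd differential polynomials. Define differential polynomials $D_\pm$ by
\[
\frac{\delta}{\delta\xi}\int B_\pm e^{\pm2\phi}du=D_\pm e^{\pm2\phi}.
\]
The commutator of $\bI_{2j-1}$ with the coefficient of $\e$ in $\bT$ vanishes for all $P$. So its normal ordered symbol is zero. This symbol is a double integral of the products of $B_+e^{2\phi}$ with $V_-$ and of $V_+$ with $B_-e^{-2\phi}$.

Take its second variational derivative in $\xi$ at two distinct points $u_1,u_2$. The terms in which the fermion of $V_\mp$ is contracted drop out. In the other terms, the contractions only shift $\phi$ near each point by a smooth function. The terms proportional to $e^{2\phi(u_1)-2\phi(u_2)}$ therefore give $D_+(u_1)+D_-(u_2)=0$, for arbitrary independent jets of the fields at $u_1$ and $u_2$. So $D_\pm=\pm c$ for a constant $c$.

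The map $\phi\mapsto-\phi$ sends $\bT$ to $(-1)^\mu\bT$. By \eqref{Tas} it preserves $\bI_{2j-1}$, while it exchanges $V_+$ and $V_-$. Thus $c=0$. A density that is odd in $\xi$ and has zero variational derivative in $\xi$ is a total derivative, by Euler's identity. This proves \eqref{scr}. \qed

\appendix
\section{Calculations}

\subsection{Proof of Proposition \ref{comm}}\label{app:comm}
Put $\mathsf h(x)=\frac12h_0+\sum_{n>0}h_nx^{-n}$. The commutation relations give
\begin{gather*}
[R^{12},e^{(1)}+e^{(2)}]=\mathsf h^{(1)}e^{(2)}-e^{(1)}\mathsf h^{(2)},\qquad[R^{12},f^{(2)}]=-\mathsf h^{(1)}f^{(2)},\\
[R^{12},h_n^{(1)}+h_n^{(2)}]=0\quad(n\ge0),\qquad[R^{12},d^{(1)}+d^{(2)}]=0,
\end{gather*}
where all currents are taken at $x$. Hence both $[R^{12},R^{13}+R^{23}]$ and $-[R^{13},R^{23}]$ equal the constant term of $(\mathsf h^{(1)}e^{(2)}-e^{(1)}\mathsf h^{(2)})f^{(3)}$. So $R$ satisfies the classical Yang--Baxter equation. Therefore so does its trigonometric extension $r^{ab}$. As $r^{ab}$ has weight zero, the $H_a$ commute.

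Let $J^{(a)}_\sigma$ be the $a$-th summand of $J_\sigma$. The formulas above and the invariance of $\Omega$ give
\[
\sum_{b\ne a}[r^{ab},J_\sigma]=\sigma\big(J_\sigma^{(a)}\mathsf h-J_\sigma\mathsf h^{(a)}\big),\qquad[r^{ab},E]=0 .
\]
On $W[\nu]$, the operator $H_a$ differs by a scalar from
\[
H_a'=\g^{-1}d^{(a)}-\Big(\frac p\g+\frac\mu2\Big)h_0^{(a)}+\frac14h_0^{(a)}h_0+\sum_{b\ne a}r^{ab},
\]
in which $\mu$ is a fixed number. Put
\[
\mathsf V_\sigma(x)=J_\sigma(x)E(x)^\sigma x^{\sigma(2p+\g\mu-\g h_0)-\g},
\]
and define $\mathsf V^{(a)}_\sigma$ in the same way with $J^{(a)}_\sigma$ in place of $J_\sigma$. We have
\[
[d^{(a)},J_\sigma]=-x\partial_xJ_\sigma^{(a)},\qquad[d^{(a)},E^\sigma]=\sigma\g\big(\mathsf h^{(a)}-\tfrac12h_0^{(a)}\big)E^\sigma,
\]
\[
[h_0^{(a)}h_0,J_\sigma]=2\sigma\big(J_\sigma^{(a)}h_0+J_\sigma h_0^{(a)}\big)+4J_\sigma^{(a)} .
\]
In the commutator with $H_a'$, the terms containing the full $J_\sigma$ cancel, and what remains is
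\[
[H_a',\mathsf V_\sigma(x)]=-\g^{-1}x\partial_x\mathsf V^{(a)}_\sigma(x).
\]

We have $E(x)J_\sigma(x')=(1-x'/x)^{-2\g\sigma}J_\sigma(x')E(x)$. So on $W[\nu]$ the integrand of \eqref{G} is, up to a constant, the analytic continuation of $\mathsf V_{\sigma_1}(x_1)\cdots\mathsf V_{\sigma_{2n}}(x_{2n})$. Its commutator with $H_a$ is therefore the divergence of a vector field on $\mathcal C_n$. For $\Re\g$ large this field vanishes at collisions, so $[H_a,G_n]=0$ by Stokes' theorem. The general case follows by continuation. \qed

\subsection{Estimates at large momentum}

\begin{Lem}\label{est}
Fix $n$, and let $\g$ be real and large. Let $|\Im p|\to\infty$ with $|\Re p|\le\frac12$. Then for $k\le n$ the coefficients of the polynomials $\cG_k$ and $\cT_k$ are $O(\mathcal E|p|^{C-2k\g})$, where $\mathcal E=e^{2\pi|\Im p|}$ and $C$ depends only on $n$. For $g_0=1-z$, $g_1=1$ and $p\to i\infty$,
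\[
\frac{\cG_n}{2\cos2\pi p}\sim\frac1{n!}\Big(\frac{\cG_1}{2\cos2\pi p}\Big)^n,\qquad\frac{\cT_n}{2\cos2\pi p}\sim\frac1{n!}\Big(\frac{\cT_1}{2\cos2\pi p}\Big)^n .
\]
\end{Lem}

\begin{proof}
Consider $\cG_k$ with $\Im p>0$. For $\Im p<0$, replace $I$ by its complement. By the proof of Lemma \ref{cont}, $\Pi$ is at most a constant times the smallest chord. So the rational function in \eqref{G} is $O(\Pi^{-M})$, with $M$ depending only on $n$. If $l_i$ are the lengths of the arcs, the integrand is then
\[
O\Big(\mathcal E\prod_il_i^{2\g-M}e^{-2l_i\Im p}\Big).
\]
Integrating gives the bound.

The case $g_0=1-z$, $g_1=1$ is the basic module of level one, where the correlator is $(-1)^n\Pi^{-2}$. Rescale the $l_i$ by $\Im p$. The factors of $\Pi$ attached to pairs of arcs are at most $1$ and tend to $1$ almost everywhere. Dominated convergence gives the asymptotic formula.

For $\cT$, take $g_0,g_1$ in a bounded set of polynomials of degree at most $n$. Put $y=2\ln|p|+x$ and $\e=\hat\e|p|^{2\g-1}$, with $\hat\e$ bounded. For $\Re x$ bounded below, the potential in \eqref{ODE} is
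\[
p^2+|p|^2e^x+|p|\,g_{(1)}\hat\e\,e^{(1-\g)x}+O(1),\qquad p^2=-|p|^2+O(|p|).
\]
Take the path that comes from $+\infty$ along $\Im x=-3\pi/2$, goes up along $\Re x=-x_0$ with $x_0$ large, and returns along $\Im x=3\pi/2$. The real part of $\int\sqrt{e^x-1}\,dx$ is strictly monotone on it. The solutions $\chi_{-1}$ and $\chi_1$ decay at its two ends. The Liouville--Green approximation for $\Wr(\chi_{-1},\chi_1)=2i\cT$ therefore gives, uniformly,
\[
\frac{\cT(\e)}{2\cos2\pi p}\to\exp(c\,g_{(1)}\hat\e),\qquad c=\pm\int\frac{e^{(1-\g)x}dx}{2\sqrt{e^x-1}} .
\]
By \eqref{lin}, $c\ne0$. Cauchy's formula in $\hat\e$ now gives both statements about $\cT$.
\end{proof}

\end{document}
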